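\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ri}{\mathrm{i}}
\newcommand{\ep}{\epsilon}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Zas}{\mathrm{Zas}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}

\title{Quantum Toda tau functions and Nekrasov partition functions\\ for an arbitrary simple gauge group}
\author{Claude}
\date{Autonomous unpublished manuscript}

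\begin{document}

\maketitle

\begin{abstract}
We prove the refined Painlev\'e/gauge theory correspondence for pure $\mathcal N=2$ gauge theory with any simple gauge group $G$. The tau functions of the canonically quantized nonautonomous Toda chain are noncommutative Zak transforms of the Nekrasov partition function of $G$ in a general $\Omega$-background. The classical limit is the Kyiv formula conjectured by Bonelli, Globlek and Tanzini, now in all types, including the exceptional and non-simply-laced ones. We also obtain $\mathbb C^2/\mathbb Z_2$ blowup relations for every $G$, and express the Schr\"odinger evolution operator as a product of tau functions.
\end{abstract}

\begin{quote}
\tableofcontents
\end{quote}

\setcounter{section}{-1}
\section{Introduction}

Bonelli, Shchechkin and Tanzini \cite{BST} identified the tau functions of the canonically quantized Painlev\'e equations with noncommutative Zak transforms of $SU(2)$ partition functions. They asked how to define these tau functions from the linear problem, how to recover the evolution kernel from them, and whether the Toda systems of other Lie groups can be quantized in the same way. For a general group even the classical correspondence has been a conjecture \cite{BGT21,BGT22}. We answer these questions for pure gauge theory with an arbitrary simple group $G$:
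\begin{itemize}
\item We define the tau functions of the quantum nonautonomous Toda chain as quotients of two evolution operators. We prove that they are noncommutative Zak transforms of the Nekrasov function of $G$ (Theorem~\ref{thm:main}).
\item We deduce the conjecture of \cite{BGT21,BGT22}. In the self-dual $\Omega$-background, the Zak transforms of the Nekrasov function are tau functions of the radial affine Toda equations (Corollary~\ref{cor:classical}).
\item We derive bilinear $\mathbb C^2/\mathbb Z_2$ blowup relations for every $G$, and rebuild the evolution operator from the tau functions (Corollaries~\ref{cor:bilinear} and \ref{cor:kernel}). The relations include the Toda-like equation, whose derivation from the Hamiltonian was left open in \cite{BST}.
\end{itemize}
The Nekrasov function is always the geometric one, that is, the generating series of equivariant volumes of Uhlenbeck spaces. Our identities are identities of formal series whose coefficients are rational in the parameters.

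For $SU(2)$ the Kyiv formula was found in \cite{GIL12,GIL13} and proved in \cite{ILT15,BS14}. Its noncommutative form goes back to \cite{BGM17} and was developed in \cite{BST25,BST}. For classical results and conjectures in type $A$ see \cite{GIL20,BGM18}. The closest predecessor of our main theorem is the blowup relation with a surface defect. It was proposed in \cite{N20,JN20} and proved for $SU(2)$ by Bershtein, Feigin and Trufanov \cite{BFT}, using the coset construction. The $SU(2)$ case of Theorem~\ref{thm:main} is essentially their relation in operator form, and the idea of comparing two neighboring levels comes from these works.

For simply-laced $G$ one could try to extend that argument through $W$-algebras \cite{ACF,BFN}. In the other types the required AGT relation is itself a proposal \cite{KMST}, and for exceptional groups there is no ADHM description. Our proof uses neither. It has three steps.

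First, an identity for Bessel functions shows that the matrix elements of the tau function are covariant under the affine Weyl group. This is an affine form of the Pieri rule for Whittaker functions \cite{vDE}, and is related to the dynamical Weyl group \cite{EV}. It forces the tau function to be the Zak transform of \emph{some} series.

Second, we express the Nekrasov function exactly through the wave function of the Toda chain. The input is Braverman's theorem \cite{Bra}, which computes the volumes of parabolic Uhlenbeck spaces. We remove the parabolic structure by localization on a space of quasi-maps, in the spirit of \cite{Bra} and of Peterson's comparison between $G/B$ and $G/P$ \cite{W}.

Third, we combine the two results into a recursion of Nakajima--Yoshioka type \cite{NY}. A symmetry of this recursion shows that the two series are equal.

\paragraph{Structure of the paper.} Section~\ref{sec:toy} illustrates the statement for $SU(2)$. Section~\ref{sec:general} introduces the quantum Toda chain and states the main theorem. Section~\ref{sec:weyl} treats the Weyl group symmetries. Section~\ref{sec:gauge} contains the geometric argument and completes the proof. Section~\ref{sec:forms} derives the bilinear relations and the classical limit.

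\section{Toy example: Quantum Painlev\'e III$_3$}
\label{sec:toy}

\paragraph{Schr\"odinger picture.} The Painlev\'e III$_3$ Hamiltonian of \cite{BST} is $qp^2q-q-tq^{-1}$, with $[p,q]=\ep$. Put $q=e^x$, represent $qp+\ep/2$ by $\ep\partial_x$, and drop the constant $-\ep^2/4$. With $D=t\,\frac{d}{dt}$, the Heisenberg dynamics corresponds to
\begin{equation}\label{toyS}
\ep\kappa D\Psi=-H\Psi,\qquad H=\ep^2\partial_x^2-e^x-te^{-x}.
\end{equation}
Let $\UU_\kappa$ be the evolution operator of \eqref{toyS}, and $H(t)=\UU_\kappa^{-1}H\UU_\kappa$. The left tau function of \cite{BST} is defined by $H(t)=\kappa(\kappa-\ep)\tau^{-1}D\tau$. This equation is solved by
\begin{equation}
\tau=\UU_{\kappa-\ep}^{-1}\UU_\kappa .
\end{equation}

\paragraph{The one-instanton term.} Set $\ep=1$ and $\kappa'=1-\kappa$. Equation \eqref{toyS} has the solutions
\[
\Psi^\kappa_a=t^{-a^2/\kappa}e^{ax}\Big(1+\frac{e^x}{1+2a}+\frac{te^{-x}}{1-2a+\kappa}+\frac{(2+\kappa)\,t}{\kappa(1+2a)(1-2a+\kappa)}+\dots\Big).
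\]
The equations with parameters $\kappa-1$ and $\kappa'$ are transposed to each other. So the diagonal matrix element of $\tau$ is the constant term in $x$ of $\Psi_a^\kappa\Psi_{-a}^{\kappa'}$. It equals
\[
t^{-a^2/\kappa\kappa'}\Big(1+\frac{2t}{\kappa\kappa'(1-4a^2)}+\dots\Big).
\]
This is the beginning of the $SU(2)$ partition function in the background $(\kappa,\kappa')$. We shall prove the corresponding statement for all matrix elements, to all orders, and for every $G$.

\section{General case: the quantum Toda chain}
\label{sec:general}

\subsection{Hamiltonian system and tau functions}

\paragraph{Root data.} Let $G$ be a simple simply connected complex group of rank $r$, with maximal torus $T$, $\ft=\operatorname{Lie}T$, and Weyl group $W$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\rho$ the half-sum of the positive roots, and $\theta=\sum m_i\alpha_i$ the highest root. The dual Coxeter number is $h^\vee=1+\rho(\theta^\vee)$. Let $Q^\vee\subset P^\vee$ be the coroot and coweight lattices, and $\omega_i$ the fundamental coweights. Put $\alpha_0=-\theta$, $m_0=1$ and $\omega_0=0$. A node $i$ is \emph{special} if $m_i=1$. The $\omega_i$ of the special nodes represent the classes in $P^\vee/Q^\vee$.

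We normalize the invariant form on $\ft$ by $(\theta^\vee,\theta^\vee)=2$, and write $a^2=(a,a)$. Put $\ell_i=\frac12(\alpha_i^\vee,\alpha_i^\vee)$, so that $(\alpha_i^\vee,a)=\ell_i\alpha_i(a)$ and $\ell_0=1$.

\paragraph{Hamiltonian.} Let $x,p$ be $\ft$-valued canonical variables, with $p\,e^{(\mu,x)}=e^{(\mu,x)}(p+\ep\mu)$. The nonautonomous Toda Hamiltonian is
\begin{equation}\label{H}
H=\frac12p^2-\sum_{i=1}^r\ell_ie^{(\alpha_i^\vee,x)}-te^{-(\theta^\vee,x)} .
\end{equation}
The Heisenberg equation is $\kappa Df=\kappa t\partial_tf+\ep^{-1}[H,f]$, and the Schr\"odinger equation is $\ep\kappa D\Psi=-H\Psi$.

Put $\beta_i=(\alpha_i^\vee,\delta_{i0})\in\ft\oplus\mathbb C$. Let $\widehat Q_+$ be the set of $\nu=\sum_{i=0}^rk_i\beta_i$ with $k_i\in\mathbb Z_{\ge0}$, and call $\sum k_i$ the height of $\nu$. For $\nu=(\mu,d)$ we write $e^\nu=t^de^{(\mu,x)}$. The Schr\"odinger equation has a unique solution of the form
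\begin{equation}
\Psi^\kappa_a=t^{-a^2/2\ep\kappa}\,e^{(a,x)/\ep}\sum_{\nu\in\widehat Q_+}c_\nu(a)\,e^\nu,\qquad c_0=1 .
\end{equation}
Its coefficients $c_\nu=c_{\mu,d}$ are determined by
\begin{equation}\label{rec}
\ep\Big(\kappa d+(a,\mu)+\tfrac12\ep\mu^2\Big)c_\nu=\sum_{i=0}^r\ell_i\,c_{\nu-\beta_i}.
\end{equation}
The evolution operator sends $e^{(a,x)/\ep}$ to $\Psi_a^\kappa$:
\begin{equation}
\UU_\kappa=U_\kappa\,t^{-p^2/2\ep\kappa},\qquad U_\kappa=\sum_\nu e^\nu c_\nu(p).
\end{equation}
The operators $f(t)=\UU_\kappa^{-1}f\,\UU_\kappa$ solve the Heisenberg equation. All formulas are homogeneous if $p,\ep,\kappa$ have dimension $1$, $e^{(\mu,x)}$ has dimension $2\rho(\mu)$, and $t$ has dimension $2h^\vee$.

\paragraph{Regularity at $\ep=0$.} Let $\mathcal A$ be the algebra of series $\sum_{\nu\in\widehat Q_+}e^\nu f_\nu(p)$, where the $f_\nu$ are rational in $p,\ep,\kappa$ and regular at the generic point of $\{\ep=0\}$.

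\begin{lemma}\label{lem:reg}
For $\omega\in P^\vee$, conjugation by $U_\kappa$ preserves $e^{(\omega,x)}\mathcal A$.
\end{lemma}

\begin{proof}
Commutators of such series are divisible by $\ep$. Hence conjugation by $\exp(S/\ep)$ preserves these spaces whenever $S\in\mathcal A$ has no term of height zero. The operator $U_\kappa=1+\dots$ is characterized by $U_\kappa^{-1}(H+\ep\kappa D)U_\kappa=\frac12p^2+\ep\kappa D$.

Suppose that $H+\ep\kappa D$ has been brought to this form up to a remainder in $\mathcal A$ whose terms of least height are $\sum e^\nu R_\nu$. These terms are removed by conjugation by $\exp(S/\ep)$ with
\[
S=-\sum e^\nu\frac{R_\nu}{\kappa d+(p,\mu)+\ep\mu^2/2}\in\mathcal A .
\]
Thus $U_\kappa$ is a product of such exponentials, of increasing heights.
\end{proof}

\paragraph{Tau functions.} For a special node $i$ define
\begin{equation}\label{tau}
\tau_i^\kappa=t^{\omega_i^2/2}\;\UU_{\kappa-\ep}^{-1}\,e^{-(\omega_i,x)}\,\UU_\kappa .
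\end{equation}
Differentiation gives
\begin{equation}\label{tauH}
H(t)=\kappa(\kappa-\ep)\,(\tau_0^\kappa)^{-1}D\tau_0^\kappa=\kappa(\kappa+\ep)\,(D\tau_0^{\kappa+\ep})\,(\tau_0^{\kappa+\ep})^{-1}.
\end{equation}
So $\tau_0^\kappa$ and $\tau_0^{\kappa+\ep}$ are the left and right tau functions in the sense of \cite{BST}.

\subsection{Partition function and the main theorem}

\paragraph{Nekrasov function.} Let $\Bun_d$ be the moduli space of $G$-bundles of instanton number $d$ on $\mathbb P^1\times\mathbb P^1$, trivialized along the two lines at infinity. Let $\mathcal U_d\supset\Bun_d$ be its Uhlenbeck space \cite{BFG}. It is an affine cone with an action of $T\times\mathbb C^*\times\mathbb C^*$, whose equivariant parameters are $a,\ep_1,\ep_2$. For such a cone, $\vol$ denotes the equivariant multiplicity at the vertex \cite{Bri}. For a vector space this is the inverse product of the weights. The partition function is
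\begin{equation}
Z(a;\ep_1,\ep_2|t)=\sum_{d\ge0}Z_d(a;\ep_1,\ep_2)\,t^d,\qquad Z_d=\vol\mathcal U_d,\qquad
\widetilde Z=t^{-a^2/2\ep_1\ep_2}Z .
\end{equation}

\paragraph{One-loop factor and initial data.} For $n\in P^\vee$ put
\begin{equation}\label{Cn}
C_n(a)=\prod_{\alpha:\ \alpha(n)>0}\ \ \prod_{\substack{j,l\ge0\\ j+l<\alpha(n)}}\frac1{-\alpha(a)-j\ep-l\kappa}\ \prod_{\substack{j,l\ge1\\ j+l\le\alpha(n)}}\frac1{\alpha(a)+j\ep+l\kappa},
\end{equation}
where $\alpha$ runs over all roots. This is symmetric in $\ep$ and $\kappa$. For $SU(2)$ it is the rational one-loop factor of \cite[Sec.~4.1]{BST}. Let
\[
\g(a)=\prod_{\alpha>0}\ep^{\alpha(a)/\ep}\,\Gamma\big(1+\alpha(a)/\ep\big).
\]
The ratio $\g(a+\ep n)/\g(a)$ is rational. As initial data we use the operators
\begin{equation}
a=p,\qquad e^{\ri(n,\eta)}=\g(p)^{-1}e^{(n,x)}\g(p),\qquad\text{so that}\quad a\,e^{\ri(n,\eta)}=e^{\ri(n,\eta)}(a+\ep n).
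\end{equation}

\begin{theorem}\label{thm:main}
For every simple $G$ and every special node $i$,
\begin{equation}\label{main}
\tau_i^\kappa=\sum_{n\in Q^\vee-\omega_i}e^{\ri(n,\eta)}\,C_n(a)\,\widetilde Z(a+\kappa n;\kappa,\ep-\kappa|t).
\end{equation}
Equivalently, the wave functions satisfy
\begin{equation}\label{comp}
t^{\omega_i^2/2}e^{-(\omega_i,x)}\,\frac{\Psi_a^\kappa}{\g(a)}=\sum_{n\in Q^\vee-\omega_i}C_n(a)\,\widetilde Z(a+\kappa n;\kappa,\ep-\kappa|t)\,\frac{\Psi^{\kappa-\ep}_{a+\ep n}}{\g(a+\ep n)} .
\end{equation}
\end{theorem}

To see the equivalence, apply $\UU_{\kappa-\ep}\tau_i^\kappa$ to $e^{(a,x)/\ep}/\g(a)$. The proof occupies the next two sections. By homogeneity we set $\ep=1$ there, unless $\ep$ is displayed.

\section{Weyl group symmetries}
\label{sec:weyl}

\subsection{Tau functions as Zak transforms}

\paragraph{Affine weights.} Consider triples $\lambda=(a,s,\kappa)\in\ft\oplus\mathbb C^2$, with $\lambda^2=a^2+2s\kappa$. Write $e^\lambda=t^se^{(a,x)}$, keeping the level $\kappa$ as a label. The vectors $\beta_i$ have level zero. They are the simple roots of the Langlands dual of the affinization of $G$. Put
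\[
\Psi_\lambda=\sum_\nu c_\nu(a)\,e^{\lambda+\nu}=t^{\lambda^2/2\kappa}\,\Psi_a^\kappa .
\]
It is the unique series $e^\lambda(1+\dots)$ satisfying
\[
\mathcal L\Psi_\lambda=\tfrac12\lambda^2\Psi_\lambda,\qquad \mathcal Le^\xi=\Big(\tfrac12\xi^2-\sum_{i=0}^r\ell_ie^{\beta_i}\Big)e^\xi .
\]

A real affine root $\gamma=\alpha+l\delta$ of $G$ defines the linear function $\gamma(\lambda)=\alpha(a)+l\kappa$. The simple ones are $\gamma_i=\alpha_i+\delta_{i0}\delta$, and $(\beta_i,\lambda)=\ell_i\gamma_i(\lambda)$. The reflections $s_i\lambda=\lambda-\gamma_i(\lambda)\beta_i$ generate $W\ltimes Q^\vee$. In the extended group $W\ltimes P^\vee$, an element $n\in P^\vee$ sends $a$ to $a+\kappa n$ and preserves $\kappa$ and $\lambda^2$.

Let $\Lambda$ be dominant, that is, $\gamma_i(\Lambda)\in\mathbb Z_{\ge0}$ for all $i$. For generic $\lambda$, triangularity gives a unique expansion
\begin{equation}\label{pieri}
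e^{-\Lambda}\Psi_\lambda=\sum_{\lambda'\in\lambda-\Lambda+\widehat Q_+}M(\lambda,\lambda')\,\Psi_{\lambda'}
\end{equation}
with rational coefficients. We set $M(\lambda,\lambda')=0$ for the other $\lambda'$. Put
\[
g_\gamma(\lambda,\lambda')=\frac{\Gamma(1+\gamma(\lambda'))}{\Gamma(1+\gamma(\lambda))}.
\]

\begin{lemma}\label{lem:cov}
The product $M(\lambda,\lambda')\,g_{\gamma_i}(\lambda,\lambda')$ is invariant under $(\lambda,\lambda')\mapsto(s_i\lambda,s_i\lambda')$. The same holds for the finite Toda chain, obtained by omitting the node $0$.
\end{lemma}

\begin{proof}
Fix $i$, and consider the Bessel series
\[
J_\lambda=\sum_{k\ge0}\frac{e^{\lambda+k\beta_i}}{k!\,\Gamma(1+\gamma_i(\lambda)+k)} .
\]
They are eigenfunctions, with eigenvalues $\lambda^2/2$, of the operator obtained from $\mathcal L$ by dropping all $e^{\beta_j}$ with $j\ne i$. If $\gamma_i(\xi)=0$, then $e^\xi J_\lambda=J_{\lambda+\xi}$. If $\gamma_i(\xi)=-1$, comparison of coefficients gives
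\[
e^\xi J_\lambda=\frac{J_{\lambda+\xi}-J_{\lambda+\xi+\beta_i}}{\gamma_i(\lambda)} .
\]
Call a matrix $A(\lambda,\lambda')$ \emph{symmetric} if $A(s_i\lambda,s_i\lambda')=A(\lambda,\lambda')$. In both cases $e^\xi$ has a symmetric matrix in the basis $J$. Taking powers, we see that for any $\gamma_i(\xi)\in\mathbb Z_{\le0}$ the operator $e^\xi$ has a symmetric matrix, and $e^\xi J_\lambda$ is a finite sum. This applies to $\xi=-\Lambda$ and to $\xi=\beta_j$, $j\neq i$.

Grade the root lattice by the sum of the coefficients of the $\beta_j$ with $j\ne i$. This grading is $s_i$-invariant. In the basis $J$, the operator $\mathcal L$ is $\lambda^2/2$ plus a symmetric matrix that raises the degree by one. Solving the eigenvalue equation degree by degree, we obtain
\begin{equation}\label{B}
\frac{\Psi_\lambda}{\Gamma(1+\gamma_i(\lambda))}=\sum_{\xi}B(\lambda,\xi)\,J_\xi,\qquad B(s_i\lambda,s_i\xi)=B(\lambda,\xi),
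\end{equation}
where $B$ is the identity in degree zero. So $e^{-\Lambda}$ also has a symmetric matrix in the basis on the left of \eqref{B}. That matrix is $Mg_{\gamma_i}$.
\end{proof}

\begin{proposition}\label{prop:zak}
There is a series $M(a;\ep_1,\ep_2|t)=1+\sum_{d\geq1}M_d(a;\ep_1,\ep_2)t^d$, with rational $M_d$ homogeneous of degree $-2dh^\vee$, such that \eqref{comp} holds for every special $i$ with $Z$ replaced by $M$.
\end{proposition}

\begin{proof}
Take $\Lambda=\Lambda_i=(\omega_i,-\omega_i^2/2,1)$ in \eqref{pieri}. We have $\gamma_j(\Lambda_i)=\delta_{ij}$ and $\Lambda_i^2=0$. The elements of length zero in $W\ltimes P^\vee$ permute the $\beta_j$ and the $\Lambda_i$, and preserve $\mathcal L$. Together with Lemma~\ref{lem:cov}, this gives for every $w\in W\ltimes P^\vee$
\begin{equation}\label{wcov}
M(\lambda,\lambda')=M(w\lambda,w\lambda')\prod_{\gamma>0,\ w\gamma<0}\frac{g_{-\gamma}(\lambda,\lambda')}{g_{\gamma}(\lambda,\lambda')} .
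\end{equation}
Here each coefficient refers to the $\Lambda_j$ determined by the class of the difference of its arguments.

The weights in \eqref{pieri} satisfy $\lambda-\lambda'=(-n,-n^2/2-d,1)$, with $n\in Q^\vee-\omega_i$ and $d\in\mathbb Z$. Let $w$ be the translation by $n$. It sends $\lambda-\lambda'$ to $(0,-d,1)$ and $a$ to $a+\kappa n$. Define
\[
M_d(a;\kappa,1-\kappa)=M\big(\lambda,\lambda-(0,-d,1)\big),
\]
and extend it by homogeneity. It vanishes for $d<0$ and equals $1$ for $d=0$. The first factor on the right of \eqref{wcov} is then $M_d(a+\kappa n;\kappa,1-\kappa)$.

The roots in the product are the $\gamma=\alpha+l\delta$ with $0\le l<\alpha(n)$ for $\alpha>0$, and with $1\le l\le\alpha(n)$ for $\alpha<0$. Put $y=\alpha(a)+l\kappa$ and $k=\alpha(n)-l$. Then $\gamma(\lambda')=y+k$, and
\[
\frac{g_{-\gamma}}{g_\gamma}=\prod_{j=0}^{k-1}\frac1{(-y-j)(y+j+1)} .
\]
Now multiply by $\g(a+n)/\g(a)$. For $\alpha>0$ with $\alpha(n)>0$, this cancels the factors $y+j+1$ with $l=0$. For $\alpha<0$ with $\alpha(n)>0$, it supplies the factors $-y-j$ with $l=0$. The result is $C_n(a)$.

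Finally, take $\lambda^2=0$, so that $\Psi_\lambda=\Psi_a^\kappa$. Then
\[
\Psi_{\lambda'}=t^{\,d-(a+\kappa n)^2/2\kappa(1-\kappa)}\,\Psi^{\kappa-1}_{a+n},
\]
which gives the power of $t$ in \eqref{comp}.
\end{proof}

\subsection{The finite Toda chain}
\label{ssec:finite}

Let $\Phi_a=e^{(a,x)}\sum_\mu c_{\mu,0}(a)e^{(\mu,x)}$ be the eigenfunction of $H|_{t=0}$, and put $\widehat\Phi_a=\Phi_a/\g(a)$. We write $Q^\vee_+$ for the cone spanned by the simple coroots, and $\CT$ for the constant term in $x$.

\paragraph{Reflection property.} The next lemma is classical, see \cite{GW}. We give a proof in our normalization.

\begin{lemma}\label{lem:refl}
The coefficients of $\widehat\Phi_a$ are entire in $a$. If $\alpha(a)\in\mathbb Z$ for a root $\alpha$, then $\widehat\Phi_{s_\alpha a}=\widehat\Phi_a$.
\end{lemma}

\begin{proof}
By \eqref{rec}, the poles of $\Phi_a$ lie on the hyperplanes $(a+\mu)^2=a^2$, where $0\neq\mu\in Q^\vee_+$. These hyperplanes are distinct. At a generic point of one of them only one denominator vanishes. So the pole is simple, and the residue satisfies the recursion for $\Phi_{a+\mu}$. Taking residues with respect to $(a+\mu)^2-a^2$, we get
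\[
\operatorname{Res}\Phi_a=r_\mu(a)\,\Phi_{a+\mu}.
\]
Put $r_\mu=0$ for $\mu\notin Q^\vee_+$.

If $\mu$ is not proportional to $\alpha_i^\vee$, then $\alpha_i(a)\notin\mathbb Z$ at a generic point of the hyperplane. Taking residues in \eqref{B} shows that $r_\mu(a)\,g_{\alpha_i}(a,a+\mu)$ is invariant under $s_i$, acting on both $a$ and $\mu$. We may lower the height of $\mu$ by simple reflections until it leaves $Q_+^\vee$ or becomes a multiple of a simple coroot. Hence $r_\mu=0$ unless $\mu=j\alpha^\vee$ with $\alpha>0$ and $j\geq1$. In that case the hyperplane is $\alpha(a)=-j$, and $a+\mu=s_\alpha a$.

The product $r_\mu\prod_{\alpha'>0,\,\alpha'\neq\alpha}g_{\alpha'}$ is unchanged at each step of the reduction. For simple $\alpha$ the product of the $g_{\alpha'}$ is $1$, and $r_\mu$ is the residue of the Bessel series. So the claim reduces to the identity $J_\lambda=J_{s_i\lambda}$ for integer $\gamma_i(\lambda)$.
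\end{proof}

\paragraph{Multiplication by $e^{-(\theta^\vee,x)}$.} By Lemma~\ref{lem:cov},
\begin{equation}\label{esigma}
e^{-(\theta^\vee,x)}\,\widehat\Phi_a=\sum_\sigma e_\sigma(a)\,\widehat\Phi_{a+\sigma},\qquad e_{w\sigma}(wa)=e_\sigma(a),\quad w\in W.
\end{equation}
The set of $\sigma$ that occur is $W$-stable and lies in $-\theta^\vee+Q_+^\vee$. It therefore consists of $0$ and the short coroots. The leading coefficient is
\begin{equation}\label{eexp}
e_{-\theta^\vee}(a)=\frac{\g(a-\theta^\vee)}{\g(a)}=\frac1{\theta(a)\,(\theta(a)-1)}\prod_{\alpha(\theta^\vee)=1}\frac1{\alpha(a)} .
\end{equation}

\paragraph{An evaluation formula.} Let $P(p)=|W|^{-1}\prod_{\alpha>0}\alpha(p)$. For $\mu\in Q^\vee$, and for $A=P(p)$ or $A=P(p)e^{-(\theta^\vee,x)}$, put
\begin{equation}\label{I}
I^A_\mu(a)=\sum_{w\in W}\frac{\g(wa)}{\prod_{\alpha>0}\alpha(wa)}\ \CT\Big[\big(A\,\widehat\Phi_{w(a+\mu)}\big)\,\Phi_{-wa}\Big].
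\end{equation}
Each constant term is a finite sum, and $I^A_\mu$ is rational in $a$.

\begin{lemma}\label{lem:I}
We have $I^P_\mu=1$ for all $\mu\in Q^\vee$, and $\sum_\sigma e_\sigma=0$.
\end{lemma}

\begin{proof}
By Euler's reflection formula,
\[
I^A_\mu(a)=\prod_{\alpha>0}\frac{\pi}{\sin\pi\alpha(a)}\ \sum_{w}\det(w)\,\CT\Big[\big(A\,\widehat\Phi_{w(a+\mu)}\big)\,\widehat\Phi_{-wa}\Big].
\]
By Lemma~\ref{lem:refl} the sum is entire, and the terms $w$ and $ws_\alpha$ cancel when $\alpha(a)\in\mathbb Z$. So $I_\mu^A$ is a polynomial.

We bound its degree. The operator $H|_{t=0}$ is symmetric for the pairing $\CT$, so $\CT[\Phi_{a+\mu}\Phi_{-a}]=\delta_{\mu0}$. Therefore $\CT[(A\Phi_{a+\mu})\Phi_{-a}]$ is the coefficient of $e^{-(\mu,x)}$ in $U^{-1}AU$, evaluated at $p=a+\mu$. Here $U=U_\kappa|_{t=0}$.

Let $[A]$ be the dimension of $A$. With $\ep$ restored, this coefficient is homogeneous of degree $[A]+2\rho(\mu)$. It is regular at $\ep=0$ by Lemma~\ref{lem:reg}. Hence it is $O(|a|^{[A]+2\rho(\mu)})$ as $a\to\infty$ in a generic direction. Also $\g(a)/\g(a+\mu)=O(|a|^{-2\rho(\mu)})$. Applying this to each term of \eqref{I}, we find $\deg I_\mu^A\le[A]-[P]$.

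It follows that $I_\mu:=I^P_\mu$ is a constant, and that $I^A_\mu=0$ for $A=Pe^{-(\theta^\vee,x)}$. By \eqref{esigma}, the second fact reads
\begin{equation}\label{Irel}
\sum_\sigma e_\sigma(a)\,I_{\mu+\sigma}=0\qquad\text{for all $a$ and $\mu$}.
\end{equation}
Let $\alpha^\vee$ be a short coroot, and consider a generic point of $\alpha(a)=1$. By \eqref{eexp} and $W$-symmetry, $e_{-\alpha^\vee}$ has a simple pole there, and the other $e_\sigma$ with $\sigma\ne0$ are regular. The left side of \eqref{esigma} is regular, and $\widehat\Phi_{a-\alpha^\vee}=\widehat\Phi_a$ on this hyperplane. So $e_0+e_{-\alpha^\vee}$ is regular. The residue of \eqref{Irel} now gives $I_{\mu-\alpha^\vee}=I_\mu$.

The short coroots generate $Q^\vee$, and $I_0=\sum_wP(wa)/\prod_{\alpha>0}\alpha(wa)=1$. So all $I_\mu$ equal $1$, and \eqref{Irel} becomes the second claim.
\end{proof}

\section{Identification with the partition function}
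\label{sec:gauge}

\subsection{Removing the parabolic structure}

\paragraph{Parabolic Uhlenbeck spaces.} We recall the facts we need from \cite{BFG,Bra}. Let $z,y$ be the coordinates on the two factors of $\mathbb P^1\times\mathbb P^1$, with equivariant parameters $\ep,\kappa$. Kashiwara's Grassmannian $\Gr$ parametrizes $G$-bundles on $\mathbb P^1_y$ trivialized on the formal neighborhood of $y=\infty$. The flag scheme $\Fl\to\Gr$ adds a Borel reduction at $y=0$. The trivial bundles form an open cell in $\Gr$, which is a free orbit of the pro-unipotent group $K=\ker(G[[y^{-1}]]\to G)$. Over this cell, $\Fl=K\times G/B$. A map from $\mathbb P^1_z$ is \emph{based} if it sends $\infty$ to the base point.

\begin{enumerate}
\item[(U1)] $\Bun_d$ is the space of based maps $\mathbb P^1_z\to\Gr$ of degree $d$. It is smooth and irreducible, and its complement in $\mathcal U_d$ has codimension at least $2$. A based map leaves the open cell along a divisor of degree $d$, the \emph{jumping divisor}. This divisor extends to a morphism $\mathcal U_d\to\operatorname{Sym}^d\mathbb C$.

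\item[(U2)] For $\nu=\sum k_i\beta_i=(\mu,d)$, the based maps $\mathbb P^1_z\to\Fl$ of degree $\nu$ form a smooth irreducible variety $\Bun_\nu$. A point of it is a bundle $F\in\Bun_d$ with a based Borel reduction along $y=0$. The variety $\Bun_\nu$ is dense in an affine cone $\mathcal U_\nu$, the parabolic Uhlenbeck space. The points of $\mathcal U_\nu$ are parabolic bundles of smaller degree together with a cycle of defects.

\item[(U3)] (Braverman.) The volumes $\vol\mathcal U_\nu$ satisfy the nonstationary Toda recursion \eqref{rec}, so $\vol\mathcal U_\nu=c_\nu(a)$. Signs are fixed so that $\mathcal U_{\beta_i}=\mathbb C^2$ has weights $\ep$ and $\ep+\alpha_i(a)+\delta_{i0}\kappa$.
\end{enumerate}

Let $v_i\in V_i$, $1\le i\le r$, be the highest vectors of the fundamental representations of $G$. Let $N\subset G$ be the maximal unipotent subgroup whose orbit through the base flag is open. A map to $\Fl$ is given by polynomial Pl\"ucker vectors with values in the fundamental modules of the affine algebra. Their top components $\psi_i\in V_i[z]$ are unaffected by $K$. They form a quasi-map $\psi$ from $\mathbb P^1$ to $G/B$ of degree
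\[
k=\sum_{i\geq1}k_i\alpha_i^\vee=\mu+d\theta^\vee .
\]
Let $\QM_k$ be the projective variety of such quasi-maps. Let $\Zas_k=\mathcal U_{(k,0)}$ be the zastava space of based ones, and $\Zas_k^\circ$ its open subset of true maps.

Let $X_d$ be the normalization of $\mathcal U_d$, and let $V_\nu$ be the closure of $\Bun_\nu$ in $X_d\times\Zas_k$ under $(F,\psi)$. The map $\mathcal U_\nu\to\mathcal U_d\times\Zas_k$ sends only the vertex to the vertex, so it is finite. It is birational onto its image, since $F$ and $\psi$ determine the reduction. Finite birational maps preserve volumes. Hence
\begin{equation}\label{volV}
\vol X_d=Z_d(a;\ep,\kappa),\qquad \vol V_\nu=c_\nu(a).
\end{equation}

\begin{proposition}\label{prop:geom}
With $P$ as in Section~\ref{ssec:finite},
\begin{equation}\label{geom}
Z_d(a;\ep,\kappa)=\sum_{w\in W}\frac1{\prod_{\alpha>0}\alpha(wa)}\sum_{\mu}P(wa+\ep\mu)\,c_{\mu,d}(wa)\,c_{-\mu,0}(-wa).
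\end{equation}
\end{proposition}

\begin{proof}
Put $m=d\theta^\vee$. Let $Y^\circ\subset\Bun_d\times\QM_m$ be the set of pairs $(F,\psi)$ that come from a Borel reduction of degree zero of $F$ along $y=0$, \emph{not necessarily based}. Thus $Y^\circ\cong G\times_B\Bun_{(0,d)}$. Let $Y$ be its closure in $X_d\times\QM_m$. The projection $\pi\colon Y\to X_d$ is projective. A generic $F$ is trivial on $y=0$, so the generic fiber of $\pi$ is $G/B$.

The torus fixed points of $X_d\times\QM_m$ are the pairs $y_{w,k}$ formed by the vertex and $\psi_i=z^{k_i}wv_i$. Here $w\in W$, and both $k$ and $m-k$ lie in $Q_+^\vee$. No tangent weight at these points is zero. We shall describe $Y$ near $y_{w,k}$ and then localize.

\emph{Step 1. A gauge action.} Let $X'\subset X_d$ be the open set where the jumping divisor lies in $|z|<1$. Let $g(z)$ be a $G$-valued function holomorphic on $|z|\le1$. For $F\in\Bun_d\cap X'$, the corresponding based map $\phi$ is given on $|z|\ge1$ by a function $u(z)\in K$. On the unit circle, factor
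\[
gug^{-1}=u_+u_- ,
\]
with $u_+$ holomorphic inside, $u_-$ holomorphic outside, and $u_-(\infty)=1$. In a unipotent or pro-unipotent group this factorization exists, is unique, and depends holomorphically on parameters. This follows by induction along the lower central series.

The maps $u_+^{-1}g\phi$ inside the circle and $u_-$ outside it glue to a based map with the same jumping divisor. Call it $g\cdot F$. This is a group action, because a based map is determined by its restriction to the disc modulo holomorphic $K$-valued functions. The action is holomorphic in $F$ and in any parameters of $g$. By (U1) and Hartogs' theorem on the normal affine variety $X_d$, it extends to $X'$.

\emph{Step 2. Local structure.} Since $Y$ is $G$-stable, it is enough to treat $w=1$. Near $y_{1,k}$ write $\psi_i=f_i(z)\,n(z)v_i$, where $n(z)\in N$ is rational and has no poles on the unit circle. Factor $f_i=f_i^{\rm in}f_i^{\rm out}$ according to the zeros inside and outside the circle. Normalize so that $f_i^{\rm in}$ is monic of degree $k_i$ and $f_i^{\rm out}(0)=1$. Factor $n$ in the two orders,
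\[
n=n_+n_-=n'_-n'_+,\qquad n_-(\infty)=1,\quad n'_+(0)=1,
\]
and put
\[
\psi_i^{\rm in}=f_i^{\rm in}\,n_-v_i,\qquad \psi_i^{\rm out}=f_i^{\rm out}\,n'_+v_i .
\]
These are polynomials. We have $\psi^{\rm in}\in\Zas_k$, while $\psi^{\rm out}$ lies in the space $\Zas'_{m-k}$ of quasi-maps based at $z=0$.

The map $n\mapsto(n_-,n_+',n_-'(\infty))$ is bijective, with holomorphic inverse. Indeed, at each step of the lower central series it is the splitting of a Laurent series into its negative, positive and constant parts. So $\psi\mapsto(\psi^{\rm in},\psi^{\rm out},n_-'(\infty))$ identifies the germ of $\QM_m$ with that of $\Zas_k\times\Zas'_{m-k}\times N$.

The function $n_+$ equals $1$ at the fixed point. Its dependence on $\psi$ extends holomorphically to a smooth ambient space, so Step 1 applies. We obtain an isomorphism of analytic germs
\begin{equation}\label{iso}
X_d\times\QM_m\to X_d\times\Zas_k\times\Zas'_{m-k}\times N,\qquad (F,\psi)\mapsto\big(n_+^{-1}\cdot F,\ \psi^{\rm in},\ \psi^{\rm out},\ n_-'(\infty)\big).
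\end{equation}
It is equivariant for the compact torus.

Put $\nu=(k-m,d)$. We claim that \eqref{iso} takes $Y^\circ$ onto $\Bun_\nu\times\Zas'^{\,\circ}_{m-k}\times N$. A point of $Y^\circ$ is a lift $\tilde\phi\colon\mathbb P^1\to\Fl$ of $\phi$. Outside the disc, $\phi$ stays in the open cell and $\tilde\phi=(u,\psi)$. So $\psi$ has no defect there, which means that $\psi^{\rm out}$ is a true map.

On the disc, consider $u_+^{-1}n_+^{-1}\tilde\phi$, where $u_\pm$ refer to $g=n_+^{-1}$. On the circle it is the image of the base point under $u_-n_-$. It therefore extends to a based lift of $n_+^{-1}\cdot F$, with top components $\psi^{\rm in}$ and degree $\nu$. Conversely, a based lift of $n_+^{-1}\cdot F$ gives a lift of $F$ over the disc, by the inverse transformation. If $\psi^{\rm out}$ is a true map, this lift glues to $(u,\psi)$ outside the disc. This proves the claim.

Taking closures, we find that the germ of $Y$ at $y_{1,k}$ is the germ of $V_\nu\times\Zas'_{m-k}\times N$. The equivariant multiplicity depends only on the tangent cone with its torus action. The space $\Zas'_{m-k}$ is $\Zas_{m-k}$ with $\ep$ replaced by $-\ep$, and has even dimension. With $\mu=k-m$, formula \eqref{volV} shows that the multiplicity of $Y$ at $y_{1,k}$ is
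\begin{equation}\label{mult}
\frac{c_{\mu,d}(a)\,c_{-\mu,0}(-a)}{\prod_{\alpha>0}\alpha(a)} .
\end{equation}
At $y_{w,k}$ one replaces $a$ by $w^{-1}a$.

\emph{Step 3. Localization.} Consider the equivariant Chern classes of the $r$ tautological line bundles on $\QM_m$. After a choice of sign and linearization, they combine into a $\ft$-valued class $\mathbf p$ that restricts to $w^{-1}a+\ep\mu$ at $y_{w,k}$. The class $\pi_*(P(\mathbf p)\cap[Y])$ has the dimension of $X_d$, so it is a multiple of $[X_d]$. The multiple is the integral over the generic fiber,
\[
\int_{G/B}P(\mathbf p)=\sum_w\frac{P(wa)}{\prod_{\alpha>0}\alpha(wa)}=1 .
\]
Under a proper map, the multiplicity of a push-forward at a fixed point is the sum of the multiplicities at the fixed points above it \cite[\S4]{Bri}. Applying this at the vertex of $X_d$ and using \eqref{mult}, we obtain \eqref{geom}.
\end{proof}

\subsection{The blowup recursion}

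\paragraph{From the wave function to the partition function.} Set $\ep=1$ again. Since $H=H|_{t=0}-te^{-(\theta^\vee,x)}$, we can solve the Schr\"odinger equation in the basis $\widehat\Phi$:
\begin{equation}\label{bexp}
\frac{\Psi_a^\kappa}{\g(a)}=t^{-a^2/2\kappa}\sum_{d\ge0}t^d\sum_{\mu\in Q^\vee}b_{\mu,d}(a)\,\widehat\Phi_{a+\mu}.
\end{equation}
Here $b_{\mu,0}=\delta_{\mu0}$, and by \eqref{esigma}
\begin{equation}\label{brec}
\Big(\kappa d+(a,\mu)+\tfrac12\mu^2\Big)b_{\mu,d}(a)=\sum_\sigma e_\sigma(a+\mu-\sigma)\,b_{\mu-\sigma,d-1}(a).
\end{equation}
For each $d$ only finitely many $b_{\mu,d}$ are nonzero, and $b_{w\mu,d}(wa)=b_{\mu,d}(a)$.

The inner sum in \eqref{geom} is the coefficient of $t^d$ in $t^{a^2/2\kappa}\CT[(P(p)\Psi^\kappa_{wa})\,\Phi_{-wa}]$. Substituting \eqref{bexp} and using Lemma~\ref{lem:I}, we get
\begin{equation}\label{Zb}
Z_d(a;1,\kappa)=\sum_\mu b_{\mu,d}(a)\,I_\mu^P=\sum_\mu b_{\mu,d}(a).
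\end{equation}

Fix a generic $a$. Let $\ev$ be the functional on the span of the $\widehat\Phi_{a+\mu}$, $\mu\in Q^\vee$, that sends each of them to $1$. Extend it linearly to series in $t$. By \eqref{Zb}, it sends $\Psi^\kappa_{a+n}/\g(a+n)$ to $\widetilde Z(a+n;1,\kappa|t)$ for every $n\in Q^\vee$. By Lemma~\ref{lem:I}, it vanishes on the image of $e^{-(\theta^\vee,x)}$.

The Schr\"odinger equation gives $-\kappa D\Psi=H\Psi$ and $\kappa^2D^2\Psi=H^2\Psi+\kappa te^{-(\theta^\vee,x)}\Psi$. Therefore
\begin{equation}\label{evH}
\ev\big(H^k\Psi_a^\kappa/\g(a)\big)=(-\kappa D)^k\,\widetilde Z(a;1,\kappa|t),\qquad k=0,1,2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:zak}, it remains to show that $M=Z$. Put $\widetilde M=t^{-a^2/2\ep_1\ep_2}M$. Apply $\ev\circ H^k$ to the identity of that proposition with $i=0$. By \eqref{evH}, for $k=0,1,2$,
\[
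(\kappa D)^k\widetilde Z(a;1,\kappa|t)=\sum_{n\in Q^\vee}C_n(a)\,\widetilde M(a+\kappa n;\kappa,1-\kappa|t)\,\big((\kappa-1)D\big)^k\widetilde Z(a+n;1,\kappa-1|t).
\]
Compare the terms of relative order $t^N$, where $N\geq1$. On the left, $\kappa D$ acts by $E=\kappa N-a^2/2$. The terms on the right are labelled by $n$ and by the instanton numbers $d$ of $Z$ and $d'$ of $M$, with $n^2/2+d+d'=N$. In such a term, $(\kappa-1)D$ acts by $E-\xi$, where
\[
\xi=(a,n)+\tfrac12(\ep+\kappa)n^2+\ep d+\kappa d'
\]
and we have restored $\ep$. Taking linear combinations of the three equations, we obtain for $k=1,2$
\begin{equation}\label{NY}
\sum_{n^2/2+d+d'=N}\xi^k\,C_n(a)\,Z_d(a+\ep n;\ep,\kappa-\ep)\,M_{d'}(a+\kappa n;\kappa,\ep-\kappa)=0 .
\end{equation}

We have $M_0=Z_0=1$. Suppose that $M_d=Z_d$ for all $d<N$. The sum of the terms of \eqref{NY} with $d,d'<N$ is then symmetric in $\ep$ and $\kappa$. Indeed, $C_n$ is symmetric, and the exchange $\ep\leftrightarrow\kappa$ is compensated by $d\leftrightarrow d'$. So the sum of the two remaining terms,
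\[
N^k\Big(\ep^kZ_N(a;\ep,\kappa-\ep)+\kappa^kM_N(a;\kappa,\ep-\kappa)\Big),
\]
is symmetric too. For $R=Z_N-M_N$ this means
\[
\ep^kR(a;\ep,\kappa-\ep)=\kappa^kR(a;\kappa,\ep-\kappa),\qquad k=1,2 .
\]
These two equations force $R=0$, which completes the induction.
\end{proof}

\section{Tau forms and the classical limit}
\label{sec:forms}

\paragraph{Bilinear relations.} Define the Hirota derivatives $\mathcal D^k$ by
\[
f\big(te^{(\ep-\kappa)s/2}\big)\,g\big(te^{(\ep+\kappa)s/2}\big)=\sum_{k\geq0}\mathcal D^k(f,g)\,\frac{s^k}{k!}.
\]
These are the $(\ep_1,\ep_2)$-Hirota derivatives of \cite{BST} in $\ln t$, for $\ep_{1,2}=(\ep\mp\kappa)/2$. The tau functions $\tau^\kappa_i$ and $\tau_i^{\kappa+\ep}$ are built from the backgrounds $(\ep_2-\ep_1,2\ep_1)$ and $(2\ep_2,\ep_1-\ep_2)$. These are the two charts of the resolution of $\mathbb C^2/\mathbb Z_2$.

\begin{corollary}\label{cor:bilinear}
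For every $G$, the Zak transforms \eqref{main} satisfy
\begin{equation}\label{D13}
\mathcal D^1(\tau_0^\kappa,\tau_0^{\kappa+\ep})=0,\qquad \mathcal D^3(\tau_0^\kappa,\tau_0^{\kappa+\ep})=\ep\,\mathcal D^2(\tau_0^\kappa,\tau_0^{\kappa+\ep}),
\end{equation}
and
\begin{equation}\label{D2}
\mathcal D^2(\tau_0^\kappa,\tau_0^{\kappa+\ep})=-\frac t2\,\UU_{\kappa-\ep}^{-1}\,e^{-(\theta^\vee,x)}\,\UU_{\kappa+\ep}.
\end{equation}
For $G=SU(N)$ the right side of \eqref{D2} equals $-\frac12t^{1/N}\tau_1^\kappa\,\tau_{N-1}^{\kappa+\ep}$.
\end{corollary}

\begin{proof}
The computation follows \cite[Sec.~1.2]{BST}. Write $H'=DH(t)$. By \eqref{tauH}, $\mathcal D^1=0$ and
\[
\mathcal D^2=\tfrac12\,\tau_0^\kappa H'\tau_0^{\kappa+\ep},\qquad
\mathcal D^3=\tfrac12\,\tau_0^\kappa\big(\ep H''-\kappa^{-1}[H(t),H']\big)\tau_0^{\kappa+\ep}.
\]
The Heisenberg equation gives $H'=-t\,\UU_\kappa^{-1}e^{-(\theta^\vee,x)}\UU_\kappa$ and $[H(t),H']=\ep\kappa(H''-H')$. This proves \eqref{D13} and \eqref{D2}. For $SU(N)$ use $\theta^\vee=\omega_1+\omega_{N-1}$ and $\omega_1^2=\omega_{N-1}^2=1-1/N$.
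\end{proof}

Equations \eqref{D13} have the same form as the first two equations of the tau form of Painlev\'e III in \cite{BST}. Their coefficients in $e^{\ri\eta}$ are $\mathbb C^2/\mathbb Z_2$ blowup relations for the Nekrasov function of $G$.

\paragraph{The evolution kernel.} Remove the classical factors from \eqref{main} and put
\[
\mathcal T^\kappa=\sum_{n\in Q^\vee}e^{\ri(n,\eta)}\,t^{n^2/2}\,C_n(a)\,Z(a+\kappa n;\kappa,\ep-\kappa|t).
\]
Let $U=U_\kappa|_{t=0}$. It does not depend on $\kappa$, and it generates the Whittaker functions of the finite Toda chain.

\begin{corollary}\label{cor:kernel}
Coefficient by coefficient,
\[
\UU_\kappa=U\cdot\lim_{m\to\infty}\big(\mathcal T^{\kappa-m\ep}\cdots\mathcal T^{\kappa-\ep}\,\mathcal T^\kappa\big)\cdot t^{-a^2/2\ep\kappa}.
\]
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} says that $\mathcal T^\kappa=U_{\kappa-\ep}^{-1}U_\kappa$, so the product telescopes. By \eqref{rec}, $c_{\mu,d}\to0$ as $\kappa\to\infty$ whenever $d\geq1$.
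\end{proof}

\paragraph{The Kyiv formula.} Now set $\ep=0$ and $\kappa=1$, so that $a$ and $\eta$ commute. Let $\mathsf G$ be the Barnes function.

\begin{corollary}\label{cor:classical}
For generic $a$ and for each special node $i$, put
\begin{equation}\label{kyiv}
\tau_i=t^{-\omega_i^2/2}\sum_{n\in Q^\vee-\omega_i}e^{\ri(n,\eta)}\;\frac{t^{(a+n)^2/2}\,Z(a+n;1,-1|t)}{\prod_{\alpha}\mathsf G\big(1+\alpha(a+n)\big)},
\end{equation}
where the product is over all roots. There are series $\tau_j$ for the remaining nodes such that
\begin{equation}\label{toda}
\tau_iD^2\tau_i-(D\tau_i)^2=-\ell_i^2\,t^{\delta_{i0}}\prod_{j\ne i}\tau_j^{-\alpha_j(\alpha_i^\vee)},\qquad i=0,\dots,r.
\end{equation}
Moreover, $D\ln\tau_0$ is the Hamiltonian \eqref{H} on the formal solution of the classical Toda chain with integration constants $a,\eta$.
\end{corollary}

\begin{proof}
By \eqref{brec} and \eqref{Zb}, $Z_d$ is regular at the generic point of $\ep_1+\ep_2=0$. So \eqref{main} has a limit at $\ep=0$. By Lemma~\ref{lem:reg}, so do the Heisenberg operators $p(t)$ and $e^{(\omega,x(t))}$. Their limits commute and satisfy
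\[
Dx=p,\qquad Dp=\sum_{i=0}^r\ell_i\alpha_i^\vee E_i,\qquad E_i=t^{\delta_{i0}}e^{(\alpha_i^\vee,x)} .
\]
Let $\tau_0$ be the limit of $\tau_0^\kappa$. By \eqref{tauH}, $D\ln\tau_0=H(t)$, and hence $D^2\ln\tau_0=-E_0$.

For every node $j$ put $\tau_j=\tau_0^{m_j}e^{-(\omega_j,x(t))}$. For special $j$, definition \eqref{tau} shows that this is the limit of $t^{-\omega_j^2/2}\tau_j^\kappa$. For $i,j\ge1$ we have $(\omega_j,\alpha_i^\vee)=\ell_i\delta_{ij}$ and $(\omega_j,\theta^\vee)=m_j$. Therefore $D^2\ln\tau_j=-\ell_j^2E_j$ for all $j$. Since $\sum_{j=0}^rm_j\alpha_j=0$, we also have
\[
\prod_{j=0}^r\tau_j^{-\alpha_j(\alpha_i^\vee)}=e^{(\alpha_i^\vee,x)}.
\]
These two identities give \eqref{toda}.

It remains to rewrite the one-loop factor. The recursion for $\mathsf G$ gives, at $\ep=0$ and $\kappa=1$,
\[
C_n(a)=\prod_{\alpha>0}\left(\frac{\Gamma(1+\alpha(a))}{\Gamma(1-\alpha(a))}\right)^{\alpha(n)}\prod_\alpha\frac{\mathsf G(1+\alpha(a))}{\mathsf G(1+\alpha(a+n))}.
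\]
The first product is absorbed by a shift of $\eta$. The factor $\prod_\alpha\mathsf G(1+\alpha(a))$ is removed by the symmetry $\tau_j\mapsto c^{m_j}\tau_j$ of \eqref{toda}. This gives \eqref{kyiv}.
\end{proof}

After rescaling $t$ and multiplying the $\tau_j$ by constants and powers of $t$, equations \eqref{toda} become the Toda system of \cite{BGT21,BGT22}. Formula \eqref{kyiv} is the solution conjectured there.

\section{Further directions}

\begin{itemize}
\item Lemma~\ref{lem:cov} applies to any dominant $\Lambda$. At level $l$ it concerns the operator $\UU_{\kappa-l\ep}^{-1}e^{-\Lambda}\UU_\kappa$. We expect its matrix elements to be the partition functions on $\mathbb C^2/\mathbb Z_l$, but have proved this only for $l=1$. The general statement would give a gauge theory meaning to the $\tau_j$ of the non-special nodes. Multiplicativity in $\Lambda$ would then give the multilinear blowup relations anticipated in \cite{BST}.

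\item For $SU(2)$, the coefficients in \eqref{pieri} are norms of Whittaker vectors in the multiplicity spaces of the coset construction \cite{BFT}. For non-simply-laced $G$, the corresponding spaces should be twisted Verma modules of a $W$-algebra. Establishing this would deduce the AGT relation proposed in \cite{KMST} from Theorem~\ref{thm:main}.

\item We have not included matter. The localization in Proposition~\ref{prop:geom} allows the insertion of a characteristic class pulled back from the Uhlenbeck space. The missing ingredient is a replacement for the Toda recursion \eqref{rec}.
\end{itemize}

\end{document}
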